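# A rational variety derived equivalent to a variety without rational points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every number field we construct two derived equivalent smooth projective fourfolds, of which the first is rational and the second has no rational point. The second is rational over every completion of the field, but has no zero-cycle of odd degree. So the existence of a rational point is not a derived invariant of rationally connected varieties. Anticanonical divisors on these fourfolds give derived equivalent Calabi–Yau threefolds, only one of which has a rational point.

**Table of Contents**

Introduction
1. A quadric that is anisotropic at one place
2. A web of curves of genus two
3. Compactified Jacobians
4. The derived equivalence
5. Rational points

## Introduction

Let $X$ and $Y$ be smooth projective varieties over a field $k$. Suppose that they are *derived equivalent*, that is, that there is a $k$-linear exact equivalence $D(X)\to D(Y)$ between their bounded derived categories of coherent sheaves. If $X$ has a $k$-rational point, must $Y$ have one? The question goes back to Esnault and was taken up for K3 surfaces in [Hassett–Tschinkel]. The answer is yes if the canonical bundle of $X$ or its inverse is ample, for then $X\cong Y$ [Bondal–Orlov]. It is also yes for curves [Antieau et al.]. In general it is no: [Addington et al. 2021] gives an abelian variety over $\mathbb Q$ that is derived equivalent to a nontrivial torsor under it, as well as a counterexample among hyperkähler fourfolds.

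These counterexamples carry nonzero holomorphic forms, and so does any product of them with another variety. They leave untouched the rationally connected varieties, where one most hopes to read off rationality and rational points from the derived category. For del Pezzo surfaces this hope is pursued in [Auel–Bernardara], and the arithmetic consequences of an exceptional collection are examined in [Ballard et al.]. As far as we know, the question has remained open for rationally connected varieties, even when $X$ is assumed to be rational over $k$.

We answer it in the negative, over every number field and in every dimension $\ge 4$. In our examples $X$ is rational over $k$, and $Y$ becomes rational over a quadratic extension and over every completion of $k$. Yet every closed point of $Y$ has even degree. This is theorem (5.3). So a variety with the derived category of a $k$-rational variety can violate the Hasse principle. Such varieties cannot be Fano, but ours have base point free anticanonical systems. We do not decide the case of rationally connected threefolds.

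The underlying mechanism is due to [Addington et al. 2021]. For a curve of genus $g$, the varieties $\operatorname{Pic}^0$ and $\operatorname{Pic}^{g-1}$ are derived equivalent. By [Poonen–Stoll], the latter has no rational point if the curve lacks a divisor of degree $g-1$ at an odd number of places. What we add is a net of curves of genus two on a geometrically rational surface, in which this parity obstruction holds for *every* member, singular or not. The relative compactified Jacobians of degree $2$ and $3$ of the net are our $X$ and $Y$. Two general points of the surface lie on just one member of the net, so $X$ is birational to the symmetric square of the surface. The surface is a blown-up quadric, and so this symmetric square is birational to a Grassmannian.

The paper is arranged as follows. Section 1 contains the number theory: it produces a quadric and three quadratic fields that all single out the same place of $k$. In section 2 we blow up the quadric in points defined over these fields and study a linear system on the result. Section 3 introduces $X$ and $Y$ and shows that they are smooth and that $X$ is rational. In section 4 we obtain the equivalence from the Poincaré sheaf of [Arinkin] and [Melo et al. 2019]. Section 5 computes the Brauer–Manin obstruction on $Y$ and draws the conclusions.

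## 1. A quadric that is anisotropic at one place

**(1.1)** We fix a number field $k$, an algebraic closure $\bar k$, and a place $v_0$ of $k$ above $2$. Varieties are geometrically integral.

We need Dirichlet's theorem in the following form. Let $\Sigma$ be a finite set of places containing the archimedean ones, and let $\beta_v\in k_v^\times$ be given for $v\in\Sigma$. Then there exist $b\in k^\times$ and a place $w\notin\Sigma$ such that $b\in\beta_v k_v^{\times2}$ for $v\in\Sigma$, $b$ is a uniformizer at $w$, and $b$ is a unit at all other places.

Indeed, the quotient of the idèle class group by $\prod_{v\in\Sigma}k_v^{\times2}\times\prod_{v\notin\Sigma}\mathcal O_v^\times$ is a quotient of a ray class group. So each of its elements is represented by a uniformizer at a place outside $\Sigma$ ([Neukirch], Ch. VII, §13). We apply this to the inverse of $(\beta_v)$.

**(1.2) Lemma.** *There exist $a,b\in k^\times$ such that none of $a,b,ab$ is a square in $k_{v_0}$, whereas at every other place at least one of them is a square.*

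*Proof.* The $\mathbb F_2$-vector space $k_{v_0}^\times/k_{v_0}^{\times2}$ has dimension $\ge3$. So it contains independent elements $a_0,b_0$ with trivial Hilbert symbol. Let $a\in k^\times$ represent $a_0$. Let $\Sigma$ consist of the archimedean places, the places above $2$, and the places where $a$ is not a unit. Choose $b$ and $w$ as in (1.1), with $b$ in the class $b_0$ at $v_0$ and a square at the other places of $\Sigma$.

Then $(a,b)_v=1$ for all $v\ne w$, and hence also for $v=w$ by the product formula. So $a$ is a square at $w$. At a place outside $\Sigma\cup\{w\}$ both $a$ and $b$ are units and there are only two classes of units modulo squares. So one of $a,b,ab$ is a square there. ∎

We put $k_1=k(\sqrt a)$, $k_2=k(\sqrt b)$ and $k_3=k(\sqrt{ab})$. Every place other than $v_0$ splits in at least one of these quadratic fields, and $v_0$ splits in none.

**(1.3) Lemma.** *There is a smooth quadric surface $Q\subset\mathbb P^3_k$ with the following properties.*

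*(i) The Galois group of $k_{v_0}$ preserves each of the two rulings of $Q$.*

*(ii) Let $K/k_{v_0}$ be a finite extension. If its degree is even, then $Q_K\cong\mathbb P^1\times\mathbb P^1$. If its degree is odd, then $Q_K$ has no closed point of odd degree.*

*(iii) $Q$ is rational over each of $k_1,k_2,k_3$.*

*Proof.* Let $(u,u')$ be a quaternion algebra over $k$ that ramifies exactly at $v_0$ and at one other finite place $v_1$. Choose $d\in k^\times$ that is a square at $v_0$ but not at $v_1$, and define $Q$ by
$$x_0^2-ux_1^2-u'x_2^2+duu'x_3^2=0 .$$
Over $k_{v_0}$ this form is equivalent to the norm form of the quaternion division algebra. Its discriminant is a square, which gives (i). A finite extension of $k_{v_0}$ splits that algebra if and only if its degree is even. The norm form is hyperbolic in that case and anisotropic otherwise. This gives (ii).

At $v_1$ the form is isotropic, because its discriminant is not a square. At the remaining places it is already isotropic in the first three variables. Since $k_i$ has local degree $2$ over $v_0$, the form is isotropic over all completions of $k_i$, and hence over $k_i$ by the Hasse–Minkowski theorem. Projection from a $k_i$-point gives (iii). ∎

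## 2. A web of curves of genus two

**(2.1)** We identify $Q_{\bar k}$ with $\mathbb P^1\times\mathbb P^1$. We say that an $8$-tuple $(p_1,p_2,q_1,\dots,q_6)$ of distinct points of $Q_{\bar k}$ is *general* if

1. the eight points lie on a unique curve $D$ of bidegree $(2,2)$, and $D$ is smooth;
2. the classes in $\operatorname{Pic}(D)$ of $\mathcal O_D(1,0)$, $\mathcal O_D(0,1)$ and the eight points satisfy no nontrivial linear relation with integer coefficients of absolute value $\le3$.

These are finitely many Zariski open conditions. To see that they can be met we may work over $\mathbb C$. Take a curve $D$ of genus one with two line bundles of degree two and eight points that are linearly independent in $\operatorname{Pic}(D)$. The two pencils embed $D$ as a curve of bidegree $(2,2)$. A second such curve through the eight points would yield a forbidden relation.

By (1.3-iii) the product of Weil restrictions
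$$R_{k_1/k}Q\times R_{k_1/k}Q\times R_{k_2/k}Q\times R_{k_3/k}Q$$
is rational over $k$, so its $k$-points are Zariski dense. Over $\bar k$ it is $Q^8$. We can therefore fix a general $8$-tuple in which $p_1,p_2$ are conjugate $k_1$-points and $q_{2i-1},q_{2i}$ are conjugate $k_i$-points ($i=1,2,3$).

**(2.2)** Let $S$ be the blow-up of $Q$ in these eight points. It is defined over $k$. We write $H$ for the pull-back of the hyperplane class, $E_i$ and $G_j$ for the exceptional curves over $p_i$ and $q_j$, and $D$ also for the strict transform of $D$. So $D$ is an anticanonical curve. Put
$$F=H-E_1-E_2,\qquad C=F+D=3H-2E_1-2E_2-\sum_{j=1}^6G_j .$$
These are classes of line bundles on $S$ over $k$, and
$$F^2=D^2=0,\quad F\cdot D=C\cdot F=C\cdot D=2,\quad C^2=4,\quad C\cdot G_j=1,\quad K_S+C=F .$$
By generality, $p_1$ and $p_2$ do not lie on a line of $Q$. So $|F|$ is a base point free pencil, and it makes $S$ a conic bundle over $\mathbb P^1$. We call a curve *vertical* if it is contained in a union of fibers.

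**(2.3) Lemma.** *The system $|C|$ is base point free of dimension $3$. Its members are geometrically connected of arithmetic genus two, and its general member is smooth.*

*Proof.* We have $h^0(F)=2$ and $h^2(F)=0$, so that $h^1(F)=0$ by Riemann–Roch. Hence
$$0\to H^0(S,F)\to H^0(S,C)\to H^0(D,C|_D)\to0$$
is exact. A line bundle of degree two on $D$ has two independent sections and no base point. So $h^0(C)=4$ and $|C|$ has no base point on $D$. The subsystem $D+|F|$ has none off $D$. Connectedness follows from $H^1(S,-C)\cong H^1(S,F)^*=0$. The rest follows from adjunction and Bertini's theorem. ∎

Let us call a member of $|C|$ over $\bar k$ *good* if it is reduced and has exactly one component that is not vertical.

**(2.4) Lemma.** *All but finitely many members of $|C|$ are good.*

*Proof.* Let $\Gamma\ne D$ be a component of a member $Z$. It is either one of the $E_i,G_j$, or the strict transform of a curve of bidegree at most $(3,3)$, whose multiplicities are at most $3$. So there are only finitely many possibilities for its class. Moreover $D\cdot\Gamma\ge1$, for otherwise $\Gamma$ would be disjoint from $D$, and the triviality of $\mathcal O(\Gamma)|_D$ would contradict generality.

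Since $F\cdot Z=2$, the nonvertical part of $Z$ is either integral or a sum $\Gamma_1+\Gamma_2$ of two sections of the conic bundle, possibly equal. In the second case $D\cdot Z=2$ forces $Z=\Gamma_1+\Gamma_2$ and $D\cdot\Gamma_i=1$. So each $\Gamma_i$ is a $(-1)$-curve and is determined by its class. This leaves finitely many $Z$.

In the first case write $Z=\Gamma+V$ with $\Gamma$ integral and $V$ vertical. As $D\cdot V\le2$, the curve $V$ can fail to be reduced only if $V=2\ell$ with $D\cdot\ell=1$. Then $D\cdot\Gamma=0$, so that $\Gamma=D$ and $F\sim2\ell$. This is impossible, since $F\cdot E_1=1$. ∎

We denote by $U\subset|C|\cong\mathbb P^3_k$ the open subset of good members.

## 3. Compactified Jacobians

**(3.1)** Let $A_0$ be an ample divisor on $S$, put $m=A_0\cdot C$, and polarize $S$ by $A=A_0+mF$. Then $A\cdot C=3m$, and a nonempty vertical subcurve $V$ of a good member satisfies $0<A\cdot V<m$. If $Z'$ is a nonempty proper subcurve of a good member, then either $Z'$ or its complement is vertical. It follows that
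$$\chi\,\frac{A\cdot Z'}{A\cdot C}\notin\mathbb Z\qquad\text{for }\chi=1,2. \tag{$*$}$$

For $\chi=1,2$ consider the projective moduli scheme of $A$-semistable sheaves of pure dimension one on $S$, with first Chern class $C$ and Euler characteristic $\chi$ ([Simpson], [Huybrechts–Lehn]). The Fitting support maps it to $|C|$, as in [Le Potier]. Let
$$\pi:M_\chi\to U$$
be the part over $U$. This is a projective morphism defined over $k$. By $(*)$ all the sheaves it parametrizes are geometrically stable. So the corresponding moduli stack $\mathfrak M_\chi$ is a $\mathbb G_m$-gerbe over $M_\chi$.

**(3.2)** A flat family of pure sheaves whose Fitting support is a given family of reduced curves on $S$ is the same thing as a flat family of torsion free sheaves of rank one on those curves. So the fiber of $\pi$ over a good member $Z$ is a compactified Jacobian of $Z$. Condition $(*)$ says that the polarization is general, so that it is a *fine compactified Jacobian* in the sense of [Melo et al. 2017].

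That paper proves that a fine compactified Jacobian of a reduced connected curve with planar singularities is a reduced connected local complete intersection. Its dimension is the arithmetic genus, and the invertible sheaves form a dense open subset. If $Z$ is smooth, then our fiber is $\operatorname{Pic}^{\chi+1}(Z)$.

**(3.3) Proposition.** *The scheme $M_\chi$ is smooth of dimension $5$ and flat over $U$. Its canonical bundle is $\pi^*\mathcal O(-2)$.*

*Proof.* Let $L$ be a stable sheaf over $\bar k$ with good support $Z$. We show that $\operatorname{Ext}^2_S(L,L)=0$. By Serre duality this amounts to showing that every $\phi:L\to L(-D)$ is zero.

Let $s:L(-D)\to L$ be multiplication by an equation of $D$. As $D$ meets $Z$, this map is not surjective. Since $L$ is simple, it follows that $s\phi=0$. So $\phi$ takes its values in $L'(-D)$, where $L'\subset L$ is the subsheaf annihilated by the ideal of $D$.

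If $D$ is not a component of $Z$, then $L'=0$ by purity. If it is, then $L'$ and $L'':=(L|_D)/\text{torsion}$ are line bundles on $D$, and $\phi$ factors through $L''$. The natural map $L'\to L''$ is injective. It is not bijective, for otherwise $L'$ would be a proper direct summand of $L$. As $D^2=0$, we get $\deg L'(-D)=\deg L'<\deg L''$, and so $\phi=0$.

Hence $M_\chi$ is smooth, of dimension $\dim\operatorname{Ext}^1(L,L)=1+C^2=5$. Its fibers over $U$ have dimension $2$, so $\pi$ is flat.

Let $p:\mathcal Z\to U$ be the universal curve. The resolution of $\mathcal O_{\mathcal Z}$ on $S\times U$ gives
$$R^1p_*\mathcal O_{\mathcal Z}\cong H^2(S,-C)\otimes\mathcal O(-1)\cong\mathcal O(-1)^{2}.$$
The locus of invertible sheaves in $M_\chi$ is smooth over $U$, with relative tangent bundle $\pi^*R^1p_*\mathcal O_{\mathcal Z}$. So its canonical bundle is $\pi^*\mathcal O(2-4)$. The complement of this locus lies over the discriminant and is nowhere dense in each fiber. It therefore has codimension $\ge2$, and the last assertion follows. ∎

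**(3.4)** Let $B\subset|C|$ be a line or a plane defined over $k$. We say that $B$ is *admissible* if it lies in $U$, its generic member is smooth, and its preimages
$$X_B\subset M_1,\qquad Y_B\subset M_2$$
are smooth. By (2.3), (2.4), (3.3) and Bertini's theorem, a general plane is admissible, and so is a general line in that plane. Since $k$ is infinite, both can be chosen over $k$.

For admissible $B$, the schemes $X_B$ and $Y_B$ are projective and flat over $B$ with geometrically integral generic fiber. So they are smooth projective varieties of dimension $\dim B+2$.

**(3.5) Proposition.** *If $B$ is an admissible plane, then $X_B$ is rational over $k$.*

*Proof.* For a smooth curve of genus two, the Abel–Jacobi map $\operatorname{Sym}^2\to\operatorname{Pic}^2$ is birational. So $X_B$ is birational to the fourfold of pairs $(Z,x+x')$, with $Z$ a smooth member of $B$ and $x+x'\in\operatorname{Sym}^2Z$.

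The net $B$ cuts out a pencil on $Z$, and so two general points of $Z$ lie on no other member of $B$. Hence $(Z,x+x')\mapsto x+x'$ is a generically injective map to the fourfold $\operatorname{Sym}^2S$. It is therefore birational.

Finally, $\operatorname{Sym}^2S$ is birational to $\operatorname{Sym}^2Q$. Assigning to two points of $Q$ the line that joins them gives a birational map from $\operatorname{Sym}^2Q$ to the Grassmannian of lines in $\mathbb P^3_k$, which is rational over $k$. ∎

**(3.6) Proposition.** *Let $B$ be admissible, and let $K$ be one of $k_1,k_2,k_3$ or a completion of $k$. Then $X_B$ and $Y_B$ are birational over $K$, and $Y_B(K)\ne\emptyset$.*

*Proof.* There is a class $N\in\operatorname{Pic}(S_{\bar K})$ that is fixed by the Galois group of $K$ and for which $C\cdot N$ is odd. For $K=k_{v_0}$ we take a ruling of $Q$, which is allowed by (1.3-i) and has $C\cdot N=3$. In all other cases $K$ contains some $k_i$, and we take $N=G_{2i}$.

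After adding a multiple of $F$ we may assume that $C\cdot N=3$. The classes $F$ and $N$ are $K$-points of the Picard scheme of $S$. By restriction they define $K(B)$-points of $\operatorname{Pic}^2$ and $\operatorname{Pic}^3$ of the generic member of $B$. So over $K$, the generic fibers of $X_B$ and $Y_B$ are both isomorphic to the Jacobian of that curve. In particular $Y_B\to B$ has a rational section over $K$, and this yields a $K$-point. ∎

## 4. The derived equivalence

**(4.1)** For a flat family $L$ of coherent sheaves on a family of projective curves, we denote by $\lambda(L)$ the determinant of cohomology. This is a line bundle on the base, and a scalar $t$ acting on $L$ acts on it as $t^{\chi(L)}$.

We shall use the following result. It is due to [Arinkin] for integral curves, and to [Melo et al. 2019] (Theorem A and §§4–6) in general.

**(4.2) Theorem.** (Arinkin, Melo–Rapagnetta–Viviani) *Let $Z$ be a reduced connected projective curve with planar singularities over an algebraically closed field of characteristic zero, and let $J,J'$ be fine compactified Jacobians of $Z$. Let $\mathcal J,\mathcal J'$ be their extensions over the base $\operatorname{Spec}R$ of an effective semiuniversal deformation of $Z$, with universal sheaves $L,L'$. Let $j$ be the inclusion of the open subset of $\mathcal J\times_R\mathcal J'$ where $L$ or $L'$ is invertible, and put*
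$$\overline P=j_*\big(\lambda(L\otimes L')^{-1}\otimes\lambda(L)\otimes\lambda(L')\big).$$
*Then $\overline P$ is coherent and flat over either factor, with maximal Cohen–Macaulay restrictions to the fibers. Its restriction to $J\times J'$ is the kernel of an equivalence $D(J)\to D(J')$.*

**(4.3)** Fix an admissible $B$, and write $X,Y$ for $X_B,Y_B$. We shall see in section 5 that $Y$ carries no universal sheaf. So we must normalize the Poincaré bundle in such a way that it descends nevertheless. The bookkeeping of weights follows [Addington et al. 2016] and [Addington et al. 2021].

Let $\mathfrak X\to X$ and $\mathfrak Y\to Y$ be the gerbes of (3.1), with tautological sheaves $L$ and $L'$. The scheme $W=X\times_BY$ is Cohen–Macaulay. Let $j:W^\circ\to W$ be the inclusion of the open subset where $L$ or $L'$ is invertible. By (3.2) its complement has codimension $\ge2$ in every fiber over $B$.

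Over $W^\circ$ we have
$$\chi(L)=1,\qquad\chi(L')=2,\qquad\chi(L\otimes L')=4 .$$
So both copies of $\mathbb G_m$ act trivially on the line bundle
$$\lambda(L\otimes L')^{-1}\otimes\lambda(L)^{4}\otimes\lambda(L')^{2},$$
which is defined on the preimage of $W^\circ$ in $\mathfrak X\times_B\mathfrak Y$. It therefore descends to a line bundle $P$ on $W^\circ$. We put $\mathcal P=j_*P$. This is a coherent sheaf on $W$, defined over $k$.

**(4.4) Lemma.** *The sheaf $\mathcal P$ is flat over $X$ and over $Y$. For every $t\in B(\bar k)$, its restriction to $X_t\times Y_t$ is the kernel of an equivalence in either direction.*

*Proof.* The formation of $j_*$ commutes with flat base change. So we may replace $B$ by the spectrum of the completed local ring of $B_{\bar k}$ at $t$. Our family of curves is then a pull-back of the semiuniversal deformation of its closed fiber, and $X,Y$ are the pull-backs of $\mathcal J,\mathcal J'$.

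By (4.2) the pull-back of $\overline P$ is flat over either factor with maximal Cohen–Macaulay fibers. So it is a maximal Cohen–Macaulay sheaf on $W$, and hence the direct image of its restriction to $W^\circ$. That restriction differs from $P$ by $\lambda(L)^3\otimes\lambda(L')$, which is an exterior product of line bundles on the two factors. So $\mathcal P$ differs from the pull-back of $\overline P$ by the same line bundle. The assertions now follow from (4.2), which is symmetric in $J$ and $J'$. ∎

**(4.5) Proposition.** *The sheaf $\mathcal P$, regarded as a sheaf on $X\times Y$, is the kernel of a $k$-linear equivalence $\Phi:D(X)\to D(Y)$.*

*Proof.* The functor $\Phi$ has a left adjoint, and the unit and counit of the adjunction commute with extension of scalars. So we may work over $\bar k$.

Let $x\in X$ be a closed point over $t\in B$, and let $i:Y_t\to Y$ be the inclusion. By flatness, $\Phi(\mathcal O_x)$ is the sheaf $i_*\mathcal P_x$. By (4.4) its only endomorphisms are scalars. Its self-extensions vanish in degrees outside $[0,\dim X]$, since $Y$ is smooth of the same dimension as $X$.

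We claim that $\operatorname{Ext}^\bullet_Y(\Phi(\mathcal O_x),\Phi(\mathcal O_{x'}))=0$ for $x'\ne x$. If $x'$ does not lie over $t$, then the supports are disjoint. If it does, then (4.4) gives
$$\operatorname{Ext}^\bullet_{Y_t}(\mathcal P_x,\mathcal P_{x'})\cong\operatorname{Ext}^\bullet_{X_t}(\mathcal O_x,\mathcal O_{x'})=0 .$$
As $i$ is a regular embedding with trivial normal bundle, $\mathbf Li^*i_*\mathcal P_x$ is a bounded complex whose cohomology sheaves are sums of copies of $\mathcal P_x$. The claim follows by adjunction.

These three properties of the objects $\Phi(\mathcal O_x)$ are the hypotheses of the criterion of Bondal and Orlov ([Huybrechts], Prop. 7.1). So $\Phi$ is fully faithful. The same argument shows that the functor $\Psi:D(Y)\to D(X)$ with kernel $\mathcal P$ is fully faithful. By Grothendieck duality the left adjoint of $\Phi$ is $E\mapsto\Psi(E^\vee)^\vee$, so it is fully faithful as well. Hence $\Phi$ is an equivalence. ∎

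## 5. Rational points

**(5.1)** Let $K\supset k$ be a field and let $y\in M_2(K)$. The fiber of the gerbe $\mathfrak M_2$ over $y$ has a class $\alpha(y)\in\operatorname{Br}(K)$. This class is compatible with extension of $K$. It vanishes if and only if $y$ is represented by a sheaf on $S_K$.

A $\mathbb G_m$-gerbe that carries a line bundle of weight $r$ has its class killed by $r$. If $N$ is a line bundle on $S_K$, then $\lambda(L'\otimes N)$ is such a line bundle, of weight $2+C\cdot N$. Taking $N$ trivial shows that $2\alpha(y)=0$. It also follows that $\alpha(y)=0$ as soon as $S_K$ carries a line bundle $N$ with $C\cdot N$ odd. Here, in contrast to (3.6), a Galois invariant class does not suffice.

**(5.2) Proposition.** *Every closed point of $M_2$ has even degree over $k$.*

*Proof.* Let $K/k$ be a finite extension and let $y\in M_2(K)$. We compute the invariant of $\alpha(y)$ at each place $w$ of $K$.

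If $w$ does not lie above $v_0$, then $K_w$ contains one of the $k_i$. So $G_{2i}$ is a divisor on $S_{K_w}$. As $C\cdot G_{2i}=1$, the invariant is $0$.

If $w$ lies above $v_0$ and $[K_w:k_{v_0}]$ is even, then $Q_{K_w}\cong\mathbb P^1\times\mathbb P^1$. The pull-back of $\mathcal O(1,0)$ has degree $3$ on $C$, and the invariant is again $0$.

Suppose finally that $w$ lies above $v_0$ and that $[K_w:k_{v_0}]$ is odd. We claim that the invariant is $\frac12$. Otherwise $y$ is represented by a sheaf $L'$ on $S_{K_w}$. It has rank one on every component of a reduced member $Z$ of $|C|$ defined over $K_w$. So in the Grothendieck group of coherent sheaves on $Z$, the class $[L']-[\mathcal O_Z]$ is an integral combination of classes of closed points. Its Euler characteristic is $2-(-1)=3$. Hence $Z$ has a closed point of odd degree, and then so has $Q_{K_w}$. This contradicts (1.3-ii).

The local invariants of $\alpha(y)$ add up to zero. So the number of places of $K$ above $v_0$ of odd local degree is even. As the local degrees above $v_0$ add up to $[K:k]$, this degree is even. ∎

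**(5.3) Theorem.** *Let $k$ be a number field and let $n\ge4$. There exist smooth projective varieties $X$ and $Y$ of dimension $n$ over $k$ such that*

*(i) $X$ and $Y$ are derived equivalent over $k$;*

*(ii) $X$ is rational over $k$;*

*(iii) $Y$ is rational over a quadratic extension of $k$ and over every completion of $k$;*

*(iv) every closed point of $Y$ has even degree. In particular, $Y(k)=\emptyset$.*

*Proof.* For $n=4$ take $X=X_B$ and $Y=Y_B$, with $B$ an admissible plane. Then (i) is (4.5), (ii) is (3.5), (iii) follows from (3.5) and (3.6), and (iv) follows from (5.2). All four properties persist if we multiply $X$ and $Y$ by $\mathbb P^{n-4}$. ∎

**(5.4) Corollary.** *Over every number field $k$ there exist derived equivalent smooth projective threefolds $X'$ and $Y'$, with trivial canonical bundle and $H^1(\mathcal O)=H^2(\mathcal O)=0$, with the following properties: $X'$ has a $k$-point, whereas $Y'$ has a point over every completion of $k$ but no closed point of odd degree.*

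*Proof.* Let $B'$ be an admissible line in an admissible plane $B$, and take $X'=X_{B'}$ and $Y'=Y_{B'}$. By (3.3) and adjunction, the canonical bundles of $X_B$ and $Y_B$ are $\pi^*\mathcal O(-1)$. So $X'$ and $Y'$ are anticanonical divisors, and their canonical bundles are trivial.

As $X_B$ is geometrically rational, both $H^1(X_B,\mathcal O)$ and $H^2(X_B,\omega)\cong H^2(X_B,\mathcal O)^*$ vanish. Hence $H^1(X',\mathcal O)=0$, and $H^2(X',\mathcal O)=0$ by duality. The same applies to $Y'$.

The canonical class of a smooth $k$-member of $B'$ is a $k$-point of $X'$. The other assertions follow from (4.5), (3.6) and (5.2). ∎

**(5.5)** *Remark.* The proof of (5.2) shows that the class in $\operatorname{Br}(Y_B)$ of the gerbe $\mathfrak Y$ has invariant $\frac12$ at every $k_{v_0}$-point and invariant $0$ at all other local points. So it gives a Brauer–Manin obstruction, and by reciprocity it does not come from $\operatorname{Br}(k)$. On a smooth fiber of $Y_B$ over a $k$-point of $B$ this is the obstruction of [Poonen–Stoll]: every smooth $k$-member of $|C|$ lacks a divisor of degree one at exactly one place, namely $v_0$.

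Our construction needs two parameters to make $X_B$ rational, and with one parameter it gives the threefolds of (5.4). This leaves us with the following.

*Question.* Is there a smooth projective threefold, rational over a number field $k$, that is derived equivalent to a threefold without $k$-points?
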